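\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lessapprox}
\newcommand{\ls}{\lesssim}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Non-uniqueness in the weakly dispersive regime]{Non-uniqueness for the dispersion-generalized Benjamin-Ono equation in the weakly dispersive regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

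\begin{abstract}
For $\alpha\in(0,1)$, the equation $\dt u+\dx D_x^\alpha u=\dx(u^2)$ is shown to be ill-posed in $H^s(\R)$ for every $s<3(1-\alpha)/4$, although its scaling exponent is only $1/2-\alpha$. A dense set of data gives rise to two different classical solutions, each of which is a strong limit of $H^\infty$-solutions. In particular, well-posedness fails in $L^2$ for all $\alpha\in(0,1)$ and in the energy space for $\alpha<3/5$. The proof uses an infinite chain of modulationally unstable wave packets which trigger each other.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Cauchy problem for the dispersion-generalized Benjamin-Ono (or fractional KdV) equation
\begin{equation}\label{eq}
\dt u+\dx D_x^\alpha u=\dx(u^2),\qquad u(0)=u_0,
\end{equation}
where $u$ is real-valued, $x\in\R$, $\alpha\in(0,1)$ and $D_x^\alpha$ has the symbol $|\xi|^\alpha$. The values $\alpha=1$ and $\alpha=2$ give the Benjamin-Ono and the Korteweg-de Vries equation, and $\alpha=1/2$ is the order of dispersion of capillary waves. Regular solutions preserve the mass and the Hamiltonian,
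\[
\int u^2dx,\qquad H(u)=\int |D_x^{\alpha/2}u|^2-\tfrac23u^3\,dx .
\]
The symmetry $u\mapsto\lambda^\alpha u(\lambda^{1+\alpha}t,\lambda x)$ singles out the regularity $1/2-\alpha$. Thus $L^2$ is subcritical for $\alpha>1/2$, and the energy space $H^{\alpha/2}$ is subcritical for $\alpha>1/3$.

The basic question of the local theory is how far weak dispersion lowers the hyperbolic threshold $s=3/2$, and in particular whether it reaches the conserved quantities when these are subcritical. We show that there is an obstruction strictly above scaling for every $\alpha\in(0,1)$.

\subsection{Known results and main theorem}
Kato's theory \cite{Kat} gives local well-posedness for $s>3/2$. The Benjamin-Ono equation is well-posed in the whole subcritical range $s>-1/2$ by work of Killip, Laurens and Vi\c{s}an \cite{KLV}. For $\alpha\in(1,2)$, Herr, Ionescu, Kenig and Koch \cite{HIKK} reached $L^2$, and Ai and Liu \cite{AL} reached $s>3(1-\alpha)/4$. Herr \cite{Her} had found this exponent earlier under a low-frequency condition.

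For $\alpha\in(0,1)$, Linares, Pilod and Saut \cite{LPS} obtained $s>3/2-3\alpha/8$ on the line, and Molinet, Pilod and Vento \cite{MPV1} obtained $s>3/2-5\alpha/4$. J\"ockel \cite{Joc} treated $s>3/2-\alpha$ on the torus. More recently, Molinet, Pilod and Vento \cite{MPV2} proved well-posedness on both domains for $s>\max\{1-3\alpha/4,\,3(1-\alpha)/2\}$ if $\alpha\geq1/3$, and for $s>3/2-\alpha/(1-\alpha)$ if $\alpha\le1/3$.

The numerical study of Klein and Saut \cite{KS} led to the conjecture that \eqref{eq} is globally well-posed for $\alpha>1/2$. In the energy space, this is proved in \cite{MPV2} for $\alpha>4/5$. As noted there, results on solitary waves \cite{LPS2,Eyc} rely on well-posedness in that space.

On the negative side, Picard iteration fails at every regularity \cite{MST}, and there is norm inflation on the torus for $s<-2$ \cite{Hur}. We know of no published result that excludes a continuous flow in a subcritical Sobolev space for $\alpha\in(0,1)$.

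\begin{thm}\label{main}
Let $\alpha\in(0,1)$ and $s<\frac34(1-\alpha)$. For every $u_0$ in a dense subset of $H^s(\R)$ there are $T_0>0$ and two solutions $u,\tilde u\in C([0,T_0];H^s\cap L^2)$ of \eqref{eq} with the following properties.
\begin{itemize}
\item[(1)] They do not coincide on any interval $[0,t]$ with $t>0$.
\item[(2)] Both are classical solutions, and they are smooth in $x$.
\item[(3)] Both are limits in $C([0,T_0];H^s\cap L^2)$ of solutions in $C([0,T_0];H^\infty)$ with Schwartz initial data.
\end{itemize}
For any given $T_0$ there are such data with arbitrarily small $H^s$-norm.
\end{thm}

By (3), the data-to-solution map for smooth data has no continuous extension to any open subset of $H^s$. Hence well-posedness cannot be restored by choosing a smaller uniqueness class.

\begin{cor}\label{cor}
The Cauchy problem \eqref{eq} is ill-posed in $L^2(\R)$ for every $\alpha\in(0,1)$, and in $H^{\alpha/2}(\R)$ for every $\alpha\in(0,3/5)$. In the second case, uniqueness fails for small solutions that conserve both the mass and the Hamiltonian.
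\end{cor}

So the energy-space version of the conjecture above is false for $1/2<\alpha<3/5$. Moreover, the threshold for well-posedness jumps by at least $1/2$ when $\alpha$ drops below the integrable value $1$. We make no claim about $s\geq3(1-\alpha)/4$ or about global regularity for smooth data. The proof uses the real line in an essential way and does not cover the torus.

\subsection{Strategy of the proof}
Take a wave packet of frequency $N$, amplitude $\ep N^\alpha$ and width $(\ep N)^{-1}$. Its envelope follows a cubic Schr\"odinger equation on the time scale $\ep^{-2}N^{-1-\alpha}$, and its $H^s$-norm is $\ep^{1/2}N^{s+\alpha-1/2}$. Both quantities can tend to zero as $N\to\infty$ exactly if $s<3(1-\alpha)/4$. For $\alpha<1$ the Schr\"odinger equation is focusing. A long flat packet is therefore unstable, and it amplifies perturbations by any power of $N$ in a short time.

One packet is not enough to destroy continuity, because the amplified perturbation is still small in $H^s$. We place packets of increasing frequencies $N_j$ at distant points $x_j$. They interact through the tails of the kernel of $\dx D_x^\alpha$. Since the mass of a packet is essentially constant, its state is transmitted through its center of mass, which obeys
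\begin{equation}\label{virial}
\frac{d}{dt}\int xu^2dx=(1+\alpha)H(u)-\frac23(1-\alpha)\int u^3dx.
\end{equation}
We first tune the data of $J$ packets so that no instability develops. Then we perturb the last packet very slightly. Its instability sets in, and this changes the last term of \eqref{virial}. By conservation of the Schr\"odinger energy, the change has a definite sign, whatever the packet does later. The preceding packet feels the change as a weak strain, which triggers its own instability, and so on. The $j$th packet is triggered before a time which does not depend on $J$ and tends to zero as $j\to\infty$. In the limit $J\to\infty$ the perturbation of the data disappears, but its effect does not.

Several ingredients come from earlier work. Christ, Colliander and Tao \cite{CCT} used the Schr\"odinger approximation to disprove uniform continuity for KdV-type equations. Modulational instability for \eqref{eq} is studied in \cite{Joh,HJ,JLL}, and M\'etivier \cite{Met} showed how high-frequency instabilities exclude H\"older continuity of a flow. Lemma \ref{tri} is a variant of estimates in \cite{KPV,Her}, and we measure differences at the regularity $-1/2$ as in \cite{Joc}. Lemma \ref{flux} uses a modified energy in the spirit of \cite{HITW,MPV1}. The tuning is a topological shooting argument as in \cite{CMM}. The idea that errors can pass through infinitely many scales in finite time goes back to Lorenz \cite{Lor}. Coiculescu and Palasek \cite{CP} used a different lacunary cascade to prove non-uniqueness for the Navier-Stokes equations.

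\subsection{Structure of the paper}
Section \ref{s2} introduces the parameters and function spaces, and Section \ref{s3} contains two multilinear estimates. In Section \ref{s4} we reduce a single packet to the Schr\"odinger equation, whose instability is analyzed in Section \ref{s5}. Section \ref{s6} shows that the packets of a chain stay separated. Their interaction is computed in Section \ref{s7}, where Theorem \ref{main} is proved.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We write $\nm{\cdot}_p$ for the spatial $L^p$-norm and $L=\dx D_x^\alpha$. The symbol of $L$ is $i\omega(\xi)$, where $\omega(\xi)=\xi|\xi|^\alpha$. For $\xi_1+\xi_2+\xi_3=0$ one has
\begin{equation}\label{res}
|\Omega|\sim\min|\xi_l|\cdot\max|\xi_l|^\alpha,\qquad \Omega:=\omega(\xi_1)+\omega(\xi_2)+\omega(\xi_3).
\end{equation}
Let $\chi$ be smooth and even with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. We set $P_{\le M}=\chi(D/M)$, $P_{>M}=1-P_{\le M}$ and $P_M=P_{\le M}-P_{\le M/2}$. Sums over $M$ are dyadic. The kernel of $P_M$ decays rapidly on the scale $1/M$, and off the origin the kernel of $L$ is a multiple of $\operatorname{sgn}(x)|x|^{-2-\alpha}$. We call these facts pseudolocality.

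Three constants are chosen in this order: a small $\delta>0$, a large $Q$, and a large $N_1$. Implicit constants depend only on $\alpha,s,\delta,Q$ and on the background datum $\phi_0$ of Section \ref{s6}, unless indicated otherwise. Exponents denoted by $C$ depend only on $\alpha$.

To a sufficiently small amplitude $\ep>0$ we attach the parameters
\begin{gather*}
S=\ep^{-\delta},\qquad h=S^{-100},\qquad \vs=S^{-2000},\qquad \Lambda=S^{1000/\alpha},\\
\Delta\sim\ep^{\alpha/10^4},\qquad \kappa_1=\Delta^{-10},\qquad\kappa=\Delta^{-100},\qquad T=\Delta\ep^{-2},\qquad\mu_0=\ep^{7/4},
\end{gather*}
where $S/\Delta$ is an integer. In Schr\"odinger units, $S$ is the lifespan, $1/h$ the length of the packet and $\Delta$ a time step. We write $A\la B$ for $A\ls S^CB$. Since $\delta$ is small, every factor $S^C$ below is much smaller than $\Delta^{-1/100}$.

Packets are normalized to frequency one. We set
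\[
\gamma_0=-\frac2{1+\alpha},\qquad\gamma_2=\frac1{2^\alpha-1},\qquad\gamma=2(\gamma_0+\gamma_2).
\]
Convexity gives $2^{1+\alpha}<3+\alpha$ for $\alpha\in(0,1)$, and hence $\gamma>0$. The slow variables are $\tau=\ep^2t$ and $y=\ep'(x-(1+\alpha)t)$, where $\ep'=\ep\sqrt{2/\omega''(1)}$. The packet with complex envelope $\psi$ is
\[
\iota_t\psi=2\ep\gamma^{-1/2}\re\big(\psi(y)e^{i(x-t)}\big).
\]
Let $\Pi$ be the sharp projection onto $|\xi|\le\Lambda$. We will compare the three equations
\begin{align}
(\dt+L)w&=\dx(w^2)+f,\label{forced}\\
(\dt+L)w&=\Pi\dx(w^2)+f,\qquad w=\Pi w,\label{trunc}\\
\psi_\tau&=i\psi_{yy}+i|\psi|^2\psi.\label{nls}
\end{align}
The linearization of $|\psi|^2\psi$ is denoted by $\N[\psi]z=2|\psi|^2z+\psi^2\bar z$.

\subsection{Function spaces}
The envelope of a real function $w$ at time $t$ is $\E_tw=e^{i\tau\dy^2}\E_0e^{tL}w$, where
\[
\widehat{\E_0w}(k)=\gamma^{1/2}(\ep'/\ep)\,1_{\xi>0}\,(\xi+\mu_0)^{-1/2}\hat w(\xi),\qquad\xi=1+\ep'k .
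\]
We define
\[
\nm w_X:=\nm{\E_tw}_2\sim\ep^{-1/2}\nm{(|\xi|+\mu_0)^{-1/2}\hat w}_2 .
\]
Note that $\nm{\Pi w}_2\le\nm w_X\le\ep^{-2}\nm w_2$. If $\hat\psi$ is supported in $|k|\ls\kappa$ and $0\le\tau\le S$, Taylor expansion of $\omega$ gives
\begin{equation}\label{iota}
\nm{\E_t\iota_t\psi-\psi}_2\la\ep\kappa^3\nm\psi_2 .
\end{equation}

Let $\sigma$ be the variable dual to $t$, and call $|\sigma+\omega(\xi)|$ the modulation. We use the Fourier restriction norms
\[
\nm w_{Y^b}=(\ep T)^{-1/2}\nm{\langle T(\sigma+\omega(\xi))\rangle^b(|\xi|+\mu_0)^{-1/2}\mathcal F_{t,x}w}_{L^2}.
\]
A \emph{window} is a time interval $I=[t_0,t_0+T]$. The restrictions of $\nm\cdot_{Y^{1/2+\delta}}$ and $T\nm\cdot_{Y^{-1/2+\delta}}$ to $I$ are denoted by $\nm\cdot_Y$ and $\nm\cdot_{Y'}$. After rescaling time, the standard linear estimates \cite[Section 2.6]{Tao} read
\begin{equation}\label{lin}
\nm w_{L^\infty_IX}\ls\nm w_Y\ls\nm{w(t_0)}_X+\nm{(\dt+L)w}_{Y'},\qquad\nm F_{Y'}\ls T^{1/2}\nm F_{L^2_IX}.
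\end{equation}
Fix a Schwartz function $\eta$ with compactly supported Fourier transform and $\eta\geq1$ on $[0,1]$, and put $\eta_I(t)=\eta((t-t_0)/T)$. If $F$ has modulation $\gtrsim\lambda$ with $\mu_0\le\lambda\le1$, then so does $\eta_IF$. Therefore
\begin{equation}\label{mod}
\nm F_{Y'}\la\lambda^{-1/2}\nm{\eta_IF}_{L^2X}.
\end{equation}
Finally, the kernel of $e^{-tL}P_\mu$ is $O(\mu^{(1-\alpha)/2}|t|^{-1/2})$, which gives the Strichartz estimate
\begin{equation}\label{str}
\nm{e^{-tL}P_\mu g}_{L^4L^\infty}\ls\mu^{(1-\alpha)/4}\nm g_2 .
\end{equation}
In particular, $\nm{\Pi w}_{L^4_IW^{1,\infty}}\la\ep^{1/2}\nm w_Y$.

\section{Multilinear estimates}\label{s3}

\subsection{Estimate of the nonlinearity}

\begin{lem}\label{tri}
Let $w_l=\Pi w_l$ and let $I'$ be a subinterval of a window. Then
\[
\nm{\Pi\dx(w_1w_2)}_{Y'}\la\Delta^{1/4}\nm{w_1}_Y\nm{w_2}_Y,\qquad
\Big|\int_{I'}\!\int w_1w_2w_3\Big|\la\ep\Delta^{1/4}\prod_{l=1}^3\nm{w_l}_Y .
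\]
If an input or the output has frequency $\ls\mu_0$, then $\Delta^{1/4}$ can be replaced by $\ep^{1/4}$.
\end{lem}
\begin{proof}
By duality, and because $1_{I'}$ is a multiplier on $Y^{1/2-\delta}$, it suffices to prove $|\iint w_1w_2w_3|\la\ep\Delta^{1/4}$ for functions of norm one in $Y^{1/2-\delta}$. Decompose $w_l$ into pieces of frequency $\mu_l\in[\mu_0,\Lambda]$ and modulation $\lambda_l\geq1/T$, where the lowest pieces contain all smaller values. Such a piece satisfies
\[
\nm{w_l}_{L^2L^2}\ls(\ep\mu_l/\lambda_l)^{1/2}(T\lambda_l)^\delta .
\]
Let $\lambda_1$ be the largest modulation. If $\mu_{\min}\gg\mu_0$, then $\lambda_1\gtrsim\mu_{\min}\mu_{\max}^\alpha$ by \eqref{res}. We place the factors in $L^2L^2$, $L^4L^\infty$ and $L^4L^2$, and use \eqref{str} and Bernstein's inequality in time. This gives the bound
\[
\ep^{3/2}\mu_{\max}\,\mu_{\min}^{1/2}\,\lambda_1^{-1/2}\Lambda^{1/4}\lambda_3^{-1/4}(T\lambda_1)^{3\delta}.
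\]
The sum over all pieces is $\la\ep^{3/2}T^{1/4}=\ep\Delta^{1/4}$. If $\mu_{\min}\ls\mu_0$, we place the corresponding factor in $L^3L^\infty$ and the others in $L^3L^2$. Bernstein's inequality then gives $\la\ep^{3/2}\mu_0T\le\ep^{5/4}$.
\end{proof}

By the contraction principle, \eqref{trunc} is uniquely solvable in $Y$ on a window if $\nm{w(t_0)}_X+\nm f_{Y'}\la1$. The solution map and its first two derivatives are $\la1$.

\subsection{Estimate of high frequencies}

\begin{lem}\label{flux}
Let $w\in C([0,t_1];H^\infty)$ solve \eqref{forced}. For $M\geq1$ put
\[
\Theta=\nm w_{L^\infty L^\infty}+\int_0^{t_1}\big(\nm w_\infty\nm{w_x}_\infty+\nm f_\infty\big)dt,\qquad
\mathfrak m=\sup_t\sum_{M'\gtrsim M}\nm{P_{M'}w}_2 .
\]
Then
\[
\nm{P_Mw(t)}_2^2\ls\nm{P_Mw(0)}_2^2+M^{-\alpha}\Theta\,\mathfrak m^2+(1+M^{-\alpha}\Theta)\,\mathfrak m\sum_{M'\sim M}\nm{P_{M'}f}_{L^1L^2}.
\]
\end{lem}
\begin{proof}
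Let $p$ be the symbol of $P_M^2$, and let $\mathcal T$ be the trilinear form with symbol $b=-\frac23\Omega^{-1}\sum_l\xi_lp(\xi_l)$ on $\xi_1+\xi_2+\xi_3=0$. The cubic terms cancel in
\[
\frac d{dt}\big(\nm{P_Mw}_2^2+\mathcal T(w,w,w)\big)=2\langle P_Mf,P_Mw\rangle+3\mathcal T(2ww_x+f,w,w).
\]
We split $b$ smoothly into pieces on which, after relabelling, $|\xi_1|\ls|\xi_2|\sim|\xi_3|\sim M'\gtrsim M$. We have
\[
\frac\Omega{\xi_1}=|\xi_1|^\alpha-\int_0^1\omega'(\xi_2+\theta\xi_1)d\theta,\qquad
\frac{\sum_l\xi_lp(\xi_l)}{\xi_1}=p(\xi_1)-\int_0^1(\xi p)'(\xi_2+\theta\xi_1)d\theta .
\]
So each piece equals $M'^{-\alpha}\mathsf b(\xi_1/M',\xi_2/M')$, multiplied by $p(\xi_1)$ if $M'\gg M$. Here $\mathsf b$ is a compactly supported smooth function of $\xi_1$, $\xi_2$ and $|\xi_1|^\alpha$, with uniform bounds. A dyadic decomposition in $\xi_1$ shows that $\mathsf b$ and $\partial_l(\xi_l\mathsf b)$ have integrable Fourier transforms. Thus the piece has the form $\int K(x_1-x_3,x_2-x_3)\prod g_l(x_l)dx_l$, where
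\begin{equation}\label{ker}
\nm K_1+\nm{y_1\partial_{y_1}K}_1+\nm{y_2\partial_{y_2}K}_1\ls M'^{-\alpha}.
\end{equation}
In particular, $|\mathcal T(w,w,w)|\ls M^{-\alpha}\nm w_\infty\mathfrak m^2$.

Let $w_<=P_{\le cM}w$ with a small $c$, and $w_>=w-w_<$. In the slots $2$ and $3$ we may replace $w$ by $w_>$, and $w_<\dx w$ by $w_<\dx w_>$. The terms containing $w_>\dx w$ are $\ls M'^{-\alpha}\nm w_\infty\nm{w_x}_\infty\mathfrak m^2$ by H\"older's inequality. The three terms containing $w_<\dx w$ are added and integrated by parts. The result is the form with arguments $(w,w_>,w_>)$ and kernel
\[
-\sum_{l=1}^3(\dx w_<)(x_l)K-\sum_{l=1}^2\big(w_<(x_l)-w_<(x_3)\big)\partial_lK,
\]
which obeys the same bound by \eqref{ker}. Finally, we place $f$ in $L^2$ if it is in slot $2$ or $3$ and $M'\sim M$, and in $L^\infty$ otherwise. Summation over $M'$ and integration in time finish the proof.
\end{proof}

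\section{Envelope estimates}\label{s4}

\subsection{One window}
Let $\psi$ be a global $H^1$-solution of \eqref{nls}. Put $\mathsf J=\chi(D_y/\kappa)\chi(D_\tau/\kappa^2)$, $A=\gamma^{-1/2}\mathsf J\psi$ and
\[
w^{(1)}=\iota_t\mathsf J\psi,\qquad w^{(2)}=\ep^2\big(\gamma_0|A|^2+2\gamma_2\re(A^2e^{2i(x-t)})\big).
\]
A \emph{remote wave} is a solution $r=\Pi r$ of $(\dt+L)r=0$ whose envelope has Fourier support in $|k|\geq\kappa_1$.

\begin{lem}\label{window}
Let $w$ solve \eqref{trunc} on a window $I\subset[0,S\ep^{-2}]$ with $\nm f_{L^\infty L^2}\le\ep^6$. Let $r$ be a remote wave with $\nm r_X\le1$. Assume that $\nm\psi_{H^1}\la1$ and $\nm{\E_t(w-r)-\psi}_2\la\kappa^{-1}$ at $t=t_0$. Then
\[
\nm{w-w^{(1)}-w^{(2)}-r}_Y+\sup_I\nm{\E_t(w-r)-\psi}_2\la\kappa^{-1}+\kappa_1^{-1/2}\nm r_X+\nm r_X^2 .
\]
\end{lem}
\begin{proof}
The conservation laws and the equation bound $\psi$ in $L^\infty(\R;H^1)\cap C^{1/2}(\R;L^2)$. Hence both $\mathsf J\psi-\psi$ and the error with which $\mathsf J\psi$ solves \eqref{nls} are $\la\kappa^{-1}$ in $L^\infty L^2$. The part of $\eta_IA$ with $\tau$-frequency $\sim\lambda$ is $\la\lambda^{-1/2}$ in $L^2_{\tau,y}$, and it vanishes for $\lambda\gg\kappa^2$. Bernstein's inequality gives
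\begin{equation}\label{max}
\nm{\eta_IA}_{L^2_yL^\infty_\tau}\la1 .
\end{equation}

\textbf{Estimating the residual.}
Insert $w^{(1)}+w^{(2)}$ into \eqref{eq}, and let $F_m$ be the part of the error containing $e^{im(x-t)}$, $|m|\le4$. Its Fourier support lies in
\[
|\xi-m|\ls\ep\kappa,\qquad|\sigma+m+(1+\alpha)(\xi-m)|\ls\ep^2\kappa^2 .
\]
The choice of $\gamma$, $\gamma_2$ and $\gamma_0$ cancels the leading terms for $|m|=1$, $2$ and $0$. For $|m|=1$ this leaves $\nm{F_m}_X\la\ep^2(\kappa^{-1}+\ep\kappa^3)$, so $\nm{F_m}_{Y'}\la\kappa^{-1}$. For $|m|\geq2$ we have $\nm{F_m}_X\la\ep^2\kappa^2$ and modulation $\gtrsim1$, so $\nm{F_m}_{Y'}\la\ep\kappa^2$ by \eqref{mod}.

For $m=0$ we have $F_0=\ep^2\gamma_0L|A|^2+\ep^4g(\tau,y)$ with $\nm g_{L^1_y}\la\kappa^2$. The second term is $\la\ep^{5/2}\kappa^2$ in $X$, hence $\la\ep^{1/2}\kappa^2$ in $Y'$. The part of the first term at frequency $\mu\ls\ep\kappa$ is $\la\ep^{1/2}\mu^{1+\alpha}$ in $X$. If $\mu\geq\mu_0$, its modulation is $\gtrsim\mu$, and \eqref{mod} gives $\la\ep^\alpha\kappa^2$ in $Y'$. The frequencies below $\mu_0$ contribute $\la\ep^{1/4}$ by \eqref{lin}.

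Altogether the residual is $\la\kappa^{-1}$ in $Y'$. The same bounds apply to $(\dt+L)w^{(2)}-\dx((w^{(1)})^2)$. Since $\nm{(\dt+L)w^{(1)}}_X\la\ep^2$, it follows that $\nm{w^{(1)}}_Y+\nm{w^{(2)}}_Y\la1$.

\textbf{Estimating the interaction with $r$.}
On the Fourier support of $r$ we have $|\omega'(\xi)-\omega'(1)|\gtrsim\ep\kappa_1$. At fixed $y$, Plancherel's theorem in time gives $\nm r_{L^2_t}\ls(\ep\kappa_1)^{-1/2}\nm r_2$. With \eqref{max} we obtain
\[
\nm{\eta_Iw^{(l)}r}_{L^2L^2}\la\ep^{l-1}\kappa_1^{-1/2}\nm r_2,\qquad l=1,2 .
\]
For $l=2$, \eqref{lin} now yields $\nm{\Pi\dx(w^{(l)}r)}_{Y'}\la\kappa_1^{-1/2}\nm r_X$. For $l=1$, let $r$ have frequency $\mu_1$ and the output frequency $\mu_2$. If $\mu_1,\mu_2\gg\mu_0$, the modulation of the product is $\gtrsim\lambda=\min\{\mu_1,\mu_2,1\}$ by \eqref{res}. As $\mu_1\mu_2/\lambda\la1$, \eqref{mod} gives the same bound. The other frequencies are covered by the last assertion of Lemma \ref{tri}.

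The estimate in $Y$ follows from \eqref{lin} and Lemma \ref{tri}. To pass between functions and envelopes we use \eqref{iota} and $\nm{w^{(2)}}_X\la\ep^{1/2}$.
\end{proof}

\subsection{Many windows}
No single solution of \eqref{nls} can be expected to approximate an unstable packet up to $\tau=S$. We correct the envelope slightly in each window instead.

\begin{pro}\label{packet}
Let $w\in C([0,t_1];H^\infty)$ solve \eqref{forced}, where $t_1\le S\ep^{-2}$. Assume that $\nm{w(0)}_{H^l}\ls_l1$ and $\nm f_{L^\infty H^l}\ls_l\ep^{10}$ for all $l$. Assume also that $\nm{\E_0w(0)-\psi_0}_2\la\kappa^{-1}$, where $\nm{\psi_0}_{H^1}^2\ls h^{-1}$. Then there is $\psi\in C([0,\ep^2t_1];H^1)$ with $\psi(0)=\psi_0$ such that:
\begin{itemize}
\item[(1)] $\nm{\E_tw-\psi}_2\le\Delta^{90}$ and $\nm{\psi_\tau-i\psi_{yy}-i|\psi|^2\psi}_{H^1}\le\Delta$;
\item[(2)] $\nm\psi_2^2\ls h^{-1}$, $\nm{\psi_y}_2^2\ls h^{-3}$, and $\nm{\psi_y}_2^2-\frac12\nm\psi_4^4$ varies by at most $\Delta$;
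\item[(3)] $\nm w_{H^l}\ls_l\Lambda^{l/2}$ for all $l$;
\item[(4)] $\int_0^t\int w^3=c_*\ep\big(\int_0^\tau\nm\psi_4^4+O(\Delta^{1/5})\big)$, where $c_*=c_*(\alpha)>0$.
\end{itemize}
If $t_1=S\ep^{-2}$, then $\psi$ depends continuously on $(w,\psi_0)\in C_tL^2\times H^1$.
\end{pro}
\begin{proof}
Clearly $\nm w_2\ls1$. By continuity we may assume $\nm{(1-\Pi)w}_{H^3}\le\ep^{10}$, because (3) improves this bound. Then $\Pi w$ solves \eqref{trunc} with a force of size at most $\ep^9$ in $L^2$. If necessary, we continue it to the end of the last window with zero force.

Let $\tau_n=n\Delta$. On the $n$th window we apply Lemma \ref{window} with a solution $\psi^n$ of \eqref{nls} and a remote wave $r^n$, starting from $\psi^0(0)=\psi_0$ and $r^0=0$. Let $e_n$ be the value of $\E_t(\Pi w-r^n)-\psi^n$ at $\tau_{n+1}$. Its part $e_n^<$ with $|k|<\kappa_1$ is added to $\psi^n(\tau_{n+1})$, which defines $\psi^{n+1}$. Its part with $|k|\geq\kappa_1$ and $0<1+\ep'k\le\Lambda$ is added to the envelope of $r^n$, which defines $r^{n+1}$. The remaining part is $\ls\ep\nm{\psi^n}_{H^1}$, which is admissible in the lemma. On $[\tau_n,\tau_{n+1}]$ we set
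\begin{equation}\label{spread}
\psi=\psi^n+\frac{\tau-\tau_n}\Delta e^{i(\tau-\tau_{n+1})\dy^2}e_n^< .
\end{equation}
This construction is continuous in $(w,\psi_0)$.

As long as $\nm{\psi^n}_{H^1}\le h^{-2}$ and $\nm{r^n}_X\le\Delta^{98}$, the lemma gives $\nm{e_n}_2\la\Delta^{100}$. There are at most $S/\Delta$ windows, so $\nm{r^{n+1}}_X\la\Delta^{99}$. Moreover, $\psi$ solves \eqref{nls} up to an error $\la\Delta^{89}$ in $H^1$. Its mass and energy therefore vary by $\la\Delta^{89}$, and $\nm\psi_4^4\ls\nm\psi_2^3\nm{\psi_y}_2$ gives $\nm{\psi_y}_2^2\ls h^{-3}$. This closes the induction and proves (1) and (2).

On each window, $\Pi w$ differs from $w^{(1)}+w^{(2)}$ by at most $\Delta^{90}$ in $Y$, and
\[
\int(w^{(1)}+w^{(2)})^3dx=3\gamma\ep^4\ep'^{-1}\nm A_4^4+O(\ep^4).
\]
So (4) follows from Lemma \ref{tri}. By \eqref{str} and $\nm\psi_\infty^2\ls h^{-2}$, the same decomposition gives $\Theta\ls S^{201}\le\Lambda^{\alpha/2}$ in Lemma \ref{flux}.

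Let $B_l=\sup_{t,\,M\geq1}(M\Lambda^{-1/2})^l\nm{P_Mw}_2$, which is finite. If $M\Lambda^{-1/2}$ exceeds a large constant depending on $l$, Lemma \ref{flux} bounds the square of this expression by $C_l+B_l^2/2$. For the other $M$ we use $\nm w_2\ls1$. Hence $B_l\ls_l1$ for all $l\geq1$, which implies (3).
\end{proof}

\subsection{Differences}

\begin{lem}\label{diff}
Let $(w,\psi)$ and $(\tilde w,\tilde\psi)$ be as in Proposition \ref{packet}. Let $v=\Pi v$ satisfy $\nm{v-(\tilde w-w)}_2\le\ep^{10}$ and
\begin{equation}\label{veq}
(\dt+L)v=\Pi\dx(2v\Pi w+v^2)+\ep^2\beta(\tau)\Pi w+g
\end{equation}
on $[0,t_1]$, with real $\beta$. Assume that for some $\beta_*\in(0,\ep^{10}]$
\[
|\beta|\le\beta_*,\qquad\nm{v(0)}_X\la\beta_*,\qquad\nm{g(t)}_2\le\ep^{10}\big(\beta_*+\sup_{[0,t]}\nm v_2\big).
\]
Then there is $z\in C([0,\ep^2t_1];L^2)$ with $z(0)=\E_0v(0)$ and
\begin{equation}\label{zeq}
z_\tau=iz_{yy}+i\N z+\beta\psi+G,\qquad\N=\int_0^1\N[\psi+\theta(\tilde\psi-\psi)]d\theta,
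\end{equation}
such that $z^*(\tau):=\beta_*+\sup_{[0,\tau]}\nm z_2$ satisfies $\nm G_2\le\Delta^{1/5}z^*$ and $\nm v_X\la z^*\la1$.
\end{lem}
\begin{proof}
In this proof, $O(\cdot)$ refers to $L^2$ and includes factors $S^C$. Let $\Phi$ be the flow of \eqref{trunc} with $f=0$ across one window, acting on envelopes. We claim that if $\nm\varphi_{H^1}\la1$, $z_0=\varphi+O(\Delta^{90})$ and $\nm\zeta_2=1$, then
\begin{equation}\label{dphi}
D\Phi(z_0)\zeta=e^{i\Delta\dy^2}\zeta+i\int_0^\Delta e^{i(\Delta-\tau)\dy^2}\N[\varphi]e^{i\tau\dy^2}\zeta\,d\tau+O(\Delta^{5/4}).
\end{equation}
Since $D^2\Phi$ is bounded, the left side equals $\kappa_1(\Phi(z_0+\zeta/\kappa_1)-\Phi(z_0))+O(\Delta^{10})$. Here we may replace $z_0$ by the projection of $\varphi$ onto the range of $\E_0\Pi$. Split $\zeta=\zeta_<+\zeta_>$ at $|k|=\kappa_1$. We apply Lemma \ref{window} with the datum $\varphi+\zeta_</\kappa_1$ and the remote wave $\zeta_>/\kappa_1$. Up to $O(\Delta^5)$, the difference quotient becomes $e^{i\Delta\dy^2}\zeta_>$ plus the corresponding quotient for \eqref{nls} in the direction $\zeta_<$. Both solutions of \eqref{nls} differ from $\varphi$ by $\la\Delta^{1/4}$ in $L^\infty$. Duhamel's formula therefore gives \eqref{dphi} with $\zeta_<$ in the integral. The missing term is negligible, because $\nm{\varphi e^{i\tau\dy^2}\zeta_>}_{L^2L^2}\ls\kappa_1^{-1/2}\nm\varphi_2$. This proves the claim.

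The functions $\Pi w$ and $\Pi w+v$ solve \eqref{trunc} with forces that differ by $F=\ep^2\beta\Pi w+g$. Let $\zeta_n$ be the envelope of $v$ at $\tau_n$, and let $\zeta_n^*=\beta_*+\max_{l\le n}\nm{\zeta_l}_2$. By \eqref{lin} and Lemma \ref{tri}, we have $\nm v_X\la\zeta_n^*$ up to $\tau_{n+1}$, and $\nm F_{Y'}\la\Delta\zeta_n^*$ on the $n$th window. The effect of $F$ is its Duhamel integral, up to $O(\Delta^{1/4}\nm F_{Y'})$. The common force changes $D\Phi$ by $O(\ep)$.

We integrate \eqref{dphi} along the segment between the two envelopes. The resulting expansion shows that $\zeta_{n+1}$ differs by $O(\Delta^{5/4}\zeta_n^*)$ from the value at $\tau_{n+1}$ of the solution of \eqref{zeq} with $G=0$ and $z(\tau_n)=\zeta_n$. We spread this mismatch over the window as in \eqref{spread}. On an incomplete last window we take $G=0$.
\end{proof}

\section{Modulational instability}\label{s5}

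Throughout this section $0\le\tau\le S$. We set $a(y)=\chi(hy)$ and $\psi_b=ae^{ia^2\tau}$.

\subsection{The linearized equation}

\begin{lem}\label{dich}
Let $\sigma\in\{1/S,1/4\}$. There are a finite-dimensional Euclidean space, a diagonal matrix $\mathsf M$ on it with entries in $[\sigma,1]$, real-linear maps $\ell_\tau$ from $L^2$ to this space with norm $\ls1$, and a right inverse $\mathsf R$ of $\ell_0$ with
\[
\nm{\mathsf Rc}_{H^2}\ls S^3|c|,\qquad\nm{y\,\mathsf Rc}_2\la|c|,
\]
such that the following holds. If $z_\tau=iz_{yy}+i\N[\psi_b]z+G$ and $\Gamma=\nm G_2+S^{-49}\nm z_2$, then
\begin{gather}
\Big|\frac d{d\tau}\ell_\tau z-\mathsf M\ell_\tau z\Big|\ls\Gamma,\label{d1}\\
\nm{z(\tau)}_2\ls S^6\Big(|\ell_\tau z|+e^{\sigma\tau}\nm{z(0)}_2+\int_0^\tau e^{\sigma(\tau-\tau')}\Gamma(\tau')d\tau'\Big).\label{d2}
\end{gather}
\end{lem}
\begin{proof}
\textbf{An autonomous model.}
Let $\mathcal L\zeta=i\zeta_{yy}+2ia^2\re\zeta$ and $B=\dy^2+2a^2$. For $\zeta=p+iq$, the equation $\zeta_\tau=\mathcal L\zeta$ reads $p_\tau=-q_{yy}$, $q_\tau=Bp$. Hence
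\[
\partial_\tau^2q_y=\mathsf Aq_y,\qquad\mathsf A=-\dy B\dy .
\]
The operator $\mathsf A$ is self-adjoint on $H^4$. It satisfies $\mathsf A\le1$, and its essential spectrum is $(-\infty,0]$. So it has finitely many eigenvalues $\lambda_n^2\geq\sigma^2$, with real orthonormal eigenfunctions $e_n$. On their span all Sobolev norms are equivalent, uniformly in $h$. Put $\mathsf M=\operatorname{diag}(\lambda_n)$ and
\[
(\ell\zeta)_n=\langle\lambda_nq_y+\dy Bp,e_n\rangle,\qquad
\mathsf Rc=-\sum_n\frac{c_n}{2\lambda_n^2}\Big(1+\frac i{\lambda_n}B\Big)\dy e_n .
\]
Direct computation gives $\ell\mathcal L=\mathsf M\ell$, $\mathcal L\mathsf R=\mathsf R\mathsf M$ and $\ell\mathsf R=1$. Also $|\ell\zeta|\ls\nm\zeta_{H^{-1}}$ and $\nm{\mathsf Rc}_{H^2}\ls S^3|c|$. The weighted bound follows from
\[
\mathsf Rc=\int_0^\infty e^{i\tau\dy^2}\big(2ia^2\re\mathsf Re^{-\tau\mathsf M}c\big)d\tau .
\]

Suppose that $\ell\zeta(0)=0$. Then the components of $q_y$ along the $e_n$ decay. On the orthogonal complement we use the spectral theorem and the Sobolev norms defined by powers of $2-\mathsf A$. This gives
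\[
\nm{q_y}_{H^{-1}}+\nm{\dy Bp}_{H^{-3}}\ls Se^{\sigma\tau}\nm{\zeta(0)}_2 .
\]
Integrating the equations in $\tau$ bounds first $p$ and then $q$ in $H^{-2}$, at the cost of a factor $S$ each. By ellipticity, $\nm{\zeta(\tau)}_2\ls S^3e^{\sigma\tau}\nm{\zeta(0)}_2$. Duhamel's formula for $(1-\mathsf R\ell)\zeta$ now gives the analogue of \eqref{d2} for $\mathcal L$.

\textbf{Reduction to the model.}
Set $\ell_\tau z=\ell(e^{-ia^2\tau}z)$. Apart from $G$, the function $e^{-ia^2\tau}z$ solves the model equation with an error $\ls hS\nm z_2$ in $H^{-1}$. This proves \eqref{d1}.

Split $z=z_1+z_2$, where $z_1=P_{\le h^{-1/2}}z$. The commutator of this projection with $\N[\psi_b]$ has norm $\ls h$, so both parts solve the equation for $z$ with a force $O(\Gamma)$. The function $e^{-ia^2\tau}z_1$ solves the model equation with a force $O(\Gamma)$ in $L^2$, because $h^{1/2}S=S^{-49}$. Moreover, $|\ell_\tau z_2|\ls h^{1/2}\nm z_2$. For the high frequencies, put $z_3=z_2+\frac12\psi_b^2\dy^{-2}\bar z_2$. Then $\nm{z_3}_2\sim\nm{z_2}_2$ and
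\[
\partial_\tau z_3=i\dy^2z_3+2ia^2z_3+O(\Gamma).
\]
Thus $\nm{z_3}_2$ grows at a rate $O(\Gamma)$, and \eqref{d2} follows.
\end{proof}

\subsection{Tuned envelopes}
A spatially uniform signal does not excite the unstable modes of a plane wave. To make the packet receptive, we add a decaying mode of size $\vs$. The function $Z$ below measures the resulting response.

\begin{lem}\label{profile}
There are a Schwartz function $W_0$ and a positive, continuous and integrable function $\mathsf m$ on $[0,\infty)$, both independent of $\ep$, and functions $\Psi,Z$ such that $\Psi(0)=a+\vs W_0$, $\nm\Psi_{H^1}\ls h^{-1/2}$ and
\begin{gather*}
\nm{\Psi_\tau-i\Psi_{yy}-i|\Psi|^2\Psi}_2\ls\vs^2,\qquad\nm{\Psi-\psi_b}_\infty\ls h^2S^6,\\
\nm\Psi_4^4=\nm a_4^4+O(hS^6),\qquad\nm Z_2+\nm Z_\infty\ls e^{-3\tau/4},\\
\nm{Z_\tau-iZ_{yy}-i\N[\Psi]Z}_2+\Big|\im\int\bar Z\Psi\,dy-\vs\mathsf m(\tau)\Big|\ls\vs^2e^{-3\tau/4}.
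\end{gather*}
\end{lem}
\begin{proof}
Insert $\Psi_b=e^{ia^2\tau}\big(a+\sum_{n=1}^{30}h^{2n}b_n(\tau,hy)\big)$ into \eqref{nls}. At order $h^{2n}$ we get $\partial_\tau b_n=2ia^2\re b_n+F_n$, where $F_n$ is determined by the earlier terms. We solve this nilpotent system with $b_n(0)=0$. By induction, $b_n$ is a polynomial in $\tau$ of degree at most $6n-2$, with smooth coefficients supported in $1\le|hy|\le2$. Hence $\Psi_b=e^{i\tau}$ for $|y|\le1/h$. Its residual is $\ls h^{-1/2}(h^2S^6)^{31}\le\vs^2$ in $L^2$.

Let $\mathcal L_1=i\dy^2+2i\re$ and $\lambda(k)=|k|\sqrt{2-k^2}$. Fix a nonzero real even $\hat p_0\in C_c^\infty$ supported in $\big||k|-1\big|\le1/10$. There we have $\lambda>0.95$. Define $W=p+iq$ by
\[
\hat p=e^{-\lambda\tau}\hat p_0,\qquad\hat q=-\lambda k^{-2}\hat p .
\]
Then $W_\tau=\mathcal L_1W$ and $\int W\,dy=0$. Since $\nm{e^{\tau\mathcal L_1}}\le e^{|\tau|}$, the equation
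\[
\partial_\tau W_2=\mathcal L_1W_2+i(2W^2+4|W|^2)
\]
can be solved by Duhamel's formula from $\tau=+\infty$. Both $W$ and $W_2$ have compact Fourier support, and polynomial weights in $y$ cost only powers of $\tau$. So all their Schwartz seminorms are $O(e^{-3\tau/4})$. We put
\[
\Psi=\Psi_b+\vs e^{i\tau}W,\qquad Z=e^{i\tau}(W+\vs W_2).
\]
In products with $W$ or $W_2$ we may replace $\Psi_b$ by $e^{i\tau}$, with an error smaller than any power of $h$. All the bounds follow, with $\mathsf m=-\int\im W_2\,dy$.

It remains to compute $\mathsf m$. We have
\[
\frac d{d\tau}\int\re W_2=-4\int pq=-\frac d{d\tau}\nm W_2^2,
\]
so $\int\re W_2=-\nm W_2^2$. Therefore
\[
\frac d{d\tau}\int\im W_2=-2\nm W_2^2+6\nm p_2^2+2\nm q_2^2=4\nm p_2^2 .
\]
Thus $\mathsf m(\tau)=4\int_\tau^\infty\nm p_2^2\,d\tau'>0$.
\end{proof}

From now on, $\ell_\tau$ and $\mathsf R$ refer to $\sigma=1/S$ unless stated otherwise. We call $\psi$ \emph{admissible} if it is given by Proposition \ref{packet} on $[0,S]$ and
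\begin{equation}\label{adm}
\psi(0)=\Psi(0)+\mathsf Rc,\qquad|c|\le\rho:=S^2\vs^2 .
\end{equation}
It is \emph{tuned} if in addition $|\ell_\tau(\psi-\Psi)|\le\rho$ on $[0,S]$.

\begin{lem}\label{tuned}
Let $\psi$ be admissible, and let $|\ell_\tau(\psi-\Psi)|\le\rho$ on $[0,\tau_1]$. Then $\nm{\psi-\Psi}_2\ls S^{11}\vs^2$ and $\nm{\psi-\psi_b}_\infty\le h$ on $[0,\tau_1]$. If $|\ell_\tau(\psi-\Psi)|$ equals $\rho$ at $\tau_1$, then it is strictly increasing near $\tau_1$.
\end{lem}
\begin{proof}
Put $z=\psi-\Psi$. As long as $\nm z_2\le\vs$, the $H^1$-bound gives $\nm z_\infty\le h^2$. Hence Lemma \ref{dich} applies with $\Gamma\ls\vs^2+S^{-49}\nm z_2$. By \eqref{d2} and continuity, $\nm z_2\ls S^9\rho$. So $\Gamma\ls\vs^2\ll\rho/S$ near $\tau_1$, and \eqref{d1} gives the last claim.
\end{proof}

\subsection{Triggering the instability}

\begin{lem}\label{quiet}
Let $\psi$ be admissible. Let $\tau_1$ be the first time with $\nm{\psi_y}_2=S^{-25}$, or $\tau_1=S$ if there is none. Then $\tau_1>1$, and $\nm{\psi-\psi_b}_\infty\ls S^{-23}$ on $[0,\tau_1]$. If $\tau_1<S$, then $\int_0^{\tau_1}\nm{\psi_y}_2^2\,d\tau\geq S^{-51}$.
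\end{lem}
\begin{proof}
Let $\varphi=P_{\le1}\psi$. As long as $\tau\le\tau_1$ and $\nm\psi_\infty\le2$, Bernstein's inequality shows that $\psi-\varphi$ and $\varphi_\tau-i|\varphi|^2\varphi$ are $O(S^{-25})$ in $L^\infty$. Hence $|\varphi|=a+O(S^{-24})$, and then $\varphi=\psi_b+O(S^{-23})$. In particular, the bound $\nm\psi_\infty\le2$ persists. The other claims follow from $\nm{\psi_y(0)}_2^2\ls h$ and $\frac d{d\tau}\nm{\psi_y}_2^2\le8\nm{\psi_y}_2^2+\Delta$.
\end{proof}

\begin{pro}\label{trigger}
Let $\psi$ be tuned and let $\tilde\psi$ be admissible. Assume that Lemma \ref{diff} applies up to $\tau_*=S^{1/2}$ with $\beta_*\geq e^{-S^{1/4}}$. Assume that $\nm{z(0)-\beta_0\psi(0)}_2\le\Delta\beta_*$ for some $\beta_0\in[0,\beta_*]$, and that
\begin{equation}\label{signal}
\Big|\beta_0\mathsf m(0)+\int_0^{\tau_*}\beta\mathsf m\,d\tau\Big|\geq S^{-1500}\beta_* .
\end{equation}
Then $\int_0^{\tau_*}\nm{\tilde\psi_y}_2^2\,d\tau\geq S^{-51}$.
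\end{pro}
\begin{proof}
Suppose not. By Lemmata \ref{tuned} and \ref{quiet}, both $\psi$ and $\tilde\psi$ equal $\psi_b+O(S^{-23})$ in $L^\infty$ on $[0,\tau_*]$. Let $n=\sup_{[0,\tau_*]}e^{-\tau/4}z^*(\tau)$. We apply Lemma \ref{dich} with $\sigma=1/4$ to \eqref{zeq}, so that
\[
\Gamma\ls h^{-1/2}\beta_*+S^{-23}ne^{\tau/4}.
\]
We integrate \eqref{d1} backwards from $\tau_*$ and insert the result into \eqref{d2}. This gives
\[
n\ls S^Ce^{-\tau_*/4}+S^7\big(h^{-1/2}\beta_*+S^{-23}n\big).
\]
Hence $z^*\le h^{-1}\beta_*e^{\tau/4}$. It follows that $\nm{\tilde\psi-\psi}_2\la\Delta+\beta_*e^{\tau/4}$, and so
\[
\nm{\psi-\Psi}_2+\nm{\tilde\psi-\Psi}_2\ls S^{11}\vs^2e^{\tau/4}.
\]
The operator $\N$ is symmetric for the real inner product. Therefore Lemma \ref{profile} yields
\[
\frac d{d\tau}\im\int\bar Zz\,dy=\vs\beta\mathsf m+O\big(S^{111}\vs^2\beta_*e^{-\tau/4}\big).
\]
Up to $O(S^{111}\vs^2\beta_*)$, the integral on the left equals $\vs\beta_0\mathsf m(0)$ at $\tau=0$ and zero at $\tau_*$. So the left side of \eqref{signal} is $\ls S^{111}\vs\beta_*=S^{-1889}\beta_*$, a contradiction.
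\end{proof}

\section{Energy estimates for a chain of packets}\label{s6}

Fix a real $\phi_0$ with $\hat\phi_0\in C_c^\infty(\R\setminus\{0\})$ for which \eqref{eq} has a solution in $C([0,1];H^\infty)$. The choice $\phi_0=0$ is allowed. For $j\geq1$ put
\[
N_{j+1}=N_j^4,\qquad x_j=R_j=N_j^Q,\qquad\ep_j=N_j^{-(1+\alpha)/(2+\delta)},
\]
and let $x_0=0$ and $R_0=x_1$. Objects attached to $\ep_j$ carry the index $j$. Note that $S_{j+1}=S_j^4$. We use the rescaling
\[
(\mathcal D_jg)(t,x)=N_j^{-\alpha}g(N_j^{-1-\alpha}t,x_j+x/N_j).
\]
The original time $t\in[0,1]$ then corresponds to $\tau=S_jt\in[0,S_j]$. For $|c_j|\le\rho_j$ we define
\[
\phi_j=\mathcal D_j^{-1}\iota_0P_{\le\kappa}\big[\chi(\ep y)(\Psi(0)+\mathsf Rc_j)\big]\qquad\text{with }\ep=\ep_j .
\]
The envelope of $\mathcal D_j\phi_j$ differs from \eqref{adm} by $\la\kappa^{-1}$. The function $\phi_j$ has frequency $\sim N_j$, and for $t\in[0,1]$
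\begin{equation}\label{free}
|\dx^le^{-tL}\phi_j(x)|\ls_{k,l}N_j^{l+2}\langle(x-x_j)/N_j\rangle^{-k}.
\end{equation}
Let $J\geq1$ and $0\le\beta_0\le x_{J+1}^{-5}$, and let $u$ be the solution of \eqref{eq} with
\begin{equation}\label{data}
u(0)=\phi_0+\phi_1+\dots+\phi_J+\beta_0\phi_J .
\end{equation}
For $0\le j\le J$ we put $\chi_j=\chi(10(x-x_j)/R_j)$ and $u_{[j]}=\chi_ju$. Let $f_j$ be the force with which $u_{[j]}$ solves \eqref{forced}. We also set
\[
\vr(x)=(x_1+|x|)^{1/Q},\qquad\mathsf r(x)=1+\min_{0\le j\le J}|x-x_j| .
\]

To control tails we write $\dx e^{-tL}g=K_t*(1-\dx^2)^{15}g$. Near the origin,
\[
\hat K_t(\xi)=i\xi e^{-it\omega(\xi)}\langle\xi\rangle^{-30}=i\xi\langle\xi\rangle^{-30}+t|\xi|^{2+\alpha}+O(|\xi|^{3+2\alpha}),
\]
and this expansion may be differentiated. At high frequencies we integrate by parts. Thus, for $l\le7$ and $t\in[0,1]$, the function $\dx^lK_t$ is bounded and
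\begin{equation}\label{tail}
\dx^lK_t(x)=c_\alpha t\,\dx^l|x|^{-3-\alpha}+O(|x|^{-4-2\alpha-l}),\qquad|x|\geq1 .
\end{equation}
Here $c_\alpha\neq0$, because $2+\alpha$ is not an even integer.

\begin{pro}\label{chain}
The solution $u$ belongs to $C([0,1];H^\infty)$. The following statements hold uniformly in $t$, $J$, $(c_j)$ and $\beta_0$.
\begin{itemize}
\item[(1)] $\nm u_{H^l(|x|\le R)}\ls_l\vr(R)^{C_0(l+1)}$ for all $l$ and all $R\geq x_1$, where $C_0=20/\alpha$.
\item[(2)] $|\dx^lu|\ls\vr^C\mathsf r^{-3-\alpha}$ for $l\le40$.
\item[(3)] $\nm{f_j}_{H^l}\ls_lR_j^{-1-\alpha}$ and $\nm u_{H^l(R_j/50\le|x-x_j|\le R_j/2)}\ls_lR_j^{-2}$ for all $l$.
\item[(4)] For $j\geq1$, Proposition \ref{packet} applies to $\mathcal D_ju_{[j]}$, with $\psi_j(0)$ given by \eqref{adm}.
\end{itemize}
\end{pro}
\begin{proof}
The mass of $u$ is $\ls1$. We work on an interval $[0,t_1]$ on which
\begin{equation}\label{boot}
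\nm u_{H^3(|x|\le R)}\le\vr(R)^5\qquad\text{for all }R\geq x_1 .
\end{equation}
This bound holds strictly at $t=0$, and we will improve it at the end.

\textbf{A weighted estimate.}
Let $\theta$ be a mollification of $\mathsf r\vr^{-6}$ at unit scale, so that $|\theta'|+|\theta''|\ls\vr^{-6}$. The operator $L$ is the sum of a convolution with a kernel $O(\langle x\rangle^{-2-\alpha})$ and of $\dx^2$ composed with a convolution with a compactly supported $L^1$-function. Since $\vr(x)/\vr(x')\ls\langle x-x'\rangle^{1/Q}$, this gives $\nm{[L,\theta]u}_2\ls\nm{\vr^{-6}u}_{H^2}\ls1$. Moreover,
\[
\Big|\int\theta^2u\,\dx(u^2)\Big|\ls\nm{\theta u}_2\nm{\theta'u}_\infty\nm u_2\ls\nm{\theta u}_2 .
\]
Applying these bounds to bounded truncations of $\theta$, we obtain
\begin{equation}\label{weight}
\nm{\mathsf r\vr^{-6}u}_2\ls1 .
\end{equation}

\textbf{Proof of (1).}
Let $\nu=C_0/Q$ and consider the finite quantity
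\[
B_k=\sup\big\{(MR^{-\nu})^k\nm{P_Mu(t)}_{L^2(|x|\le R)}:\ M\geq1,\ R\geq\max\{x_1,M^4\},\ t\le t_1\big\}.
\]
Pairs with $MR^{-\nu}\ls_k1$ contribute $\ls_k1$. Take any other pair. After enlarging $R$ by a bounded factor, we have $\mathsf r\gtrsim R$ for $R/2\le|x|\le4R$. On this set $|u|\le R^{-1/2}$ by \eqref{boot} and \eqref{weight}.

Let $\chi^R=\chi(x/R)$. The function $w=\chi^Ru$ solves \eqref{forced} with
\begin{equation}\label{force}
f=[L,\chi^R]u+\dx\big(\chi^R(1-\chi^R)u^2\big)-(\dx\chi^R)u^2 .
\end{equation}
In Lemma \ref{flux} we have $\Theta\ls\vr(R)^{10}\ls M^{\alpha/2}$ and $\nm{P_Mw(0)}_2\ls_kR^{-k}$. By pseudolocality,
\[
\mathfrak m+\frac{R^{1/2}}M\sum_{M'\sim M}\nm{P_{M'}f}_{L^\infty L^2}\ls_kR^{-k}+\sup_t\sum_{M'\gtrsim M}\nm{P_{M'}u}_{L^2(|x|\le4R)}.
\]
We bound the summands by using $B_k$ with the radius $\max\{4R,M'^4\}\ls R(M'/M)^4$. Since $4\nu\le1/2$, the right side is $\ls_k(1+B_k)(MR^{-\nu})^{-k}$. Lemma \ref{flux} therefore gives
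\[
(MR^{-\nu})^{2k}\nm{P_Mw}_2^2\ls_k1+M^{-\alpha/2}B_k^2 .
\]
Hence $B_k\ls_k1$ for all $k\geq1$, which implies (1).

\textbf{Proof of (2).}
Interpolation between (1) and \eqref{weight} on unit intervals gives $|\dx^lu|\ls\vr^C\mathsf r^{-3/4}$ for $l\le130$. We insert this into Duhamel's formula and use \eqref{free} and \eqref{tail}. For $p>1/2$ and large $Q$, the decay exponent $p$ improves to $\min\{2p-C/Q,3+\alpha\}$, at the cost of $30$ derivatives. Three such steps give (2).

\textbf{Proof of (3).}
Fix $k$, and write $R=R_j$ and $\vr=\vr(R)$. By (1) we may assume that $R$ is large in terms of $k$. On the set $R/100\le|x-x_j|\le3R/4$ we have $|u|\ls R^{-3}$. Shrink this set by $nR^{1/2}$, and let $q_n$ be the supremum of $|P_{>8^{n-k}}u|$ over the smaller set and over $t\le t_1$. Then $q_n\ls_kR^{-3}$ for $1\le n\le k$.

To estimate $q_{n+1}$, note that the frequencies above $\vr^{2C_0}$ contribute $O_k(R^{-k})$ by (1). For the other frequencies we use Duhamel's formula. Its kernel has $L^1$-norm $\ls_k\vr^C$ and is negligible for $|x|\geq R^{1/2}$. The source $u^2$ may be replaced by $u^2-(P_{\le8^{n-k}}u)^2$. Thus $q_{n+1}\ls_kR^{-1}q_n+R^{-k}$, and so $q_k\ls_kR^{-k}$. In other words, $P_{>1}u$ is smaller than any power of $R$ there. Interpolation with (1) gives the second bound in (3).

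The force $f_j$ has the form \eqref{force}. We cut $u$ into a part supported in $R/50\le|x-x_j|\le R/2$ and a part at distance $\gtrsim R$ from the support of $\dx\chi_j$. The first part has just been estimated. The second part enters only the commutator, and only through the kernel of $L$ at distances $\gtrsim R$. Schur's test gives the bound $R^{-1-\alpha}$.

\textbf{Conclusion.}
For large $Q$, statement (4) follows from (3) and \eqref{free}. Hence $\nm{u_{[j]}}_{H^3}\ls N_j^4$ for $j\geq1$. By (3), the usual energy estimate for the difference between $u_{[0]}$ and the solution with datum $\phi_0$ gives $\nm{u_{[0]}}_{H^3}\ls1$. By (2),
\begin{equation}\label{gaps}
\Big\lVert u-\sum_ju_{[j]}\Big\rVert_{H^3(|x|\geq R)}\ls(x_1+R)^{-2},\qquad R\geq0 .
\end{equation}
Thus $\nm u_{H^3(|x|\le R)}\ls\vr(R)^4$, which improves \eqref{boot} for large $N_1$. As $\nm u_{H^3}\ls N_J^4$, the solution extends to $[0,1]$.
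\end{proof}

\section{Proof of the main theorem}\label{s7}

We may increase $s$, so we assume $s\geq0$. Functions whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$ are dense in $H^s$. By local existence and scaling, it suffices to take $T_0=1$ and to find data arbitrarily close to the function $\phi_0$ of Section \ref{s6}. There are five steps. The first one defines two solutions with $J$ packets. The next three pass the instability from one packet to the preceding one, and the last one lets $J\to\infty$.

\medskip
\textbf{Step 1: Tuning.}
Take $\beta_0=0$ in \eqref{data}. We claim that all the envelopes $\psi_j$ are tuned for some $c=(c_1,\dots,c_J)$ in the product $\mathcal B$ of the balls $|c_j|\le\rho_j$. Consider the path
\[
\mathbf c(t)=\big(\ell_{j,S_jt}(\psi_j-\Psi_j)(S_jt)\big)_{1\le j\le J}.
\]
It starts at $c$ and depends continuously on $c$. If the claim were false, it would reach $\partial\mathcal B$ at a first time $t(c)<1$ for every $c$. By Lemma \ref{tuned}, it leaves $\mathcal B$ immediately afterwards, so $t(c)$ is continuous. Then $c\mapsto\mathbf c(t(c))$ would retract $\mathcal B$ onto $\partial\mathcal B$, which contradicts Brouwer's theorem.

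Fix such a $c$ and call the solution $u$. Let $\tilde u$ be the solution with the same $c$ and with $\beta_0=x_{J+1}^{-5-\alpha}$. Its envelopes satisfy $\tilde\psi_j(0)=\psi_j(0)$. Put
\[
\mathcal K_j(t)=\int_0^{S_jt}\nm{\dy\tilde\psi_j}_2^2\,d\tau .
\]
This function is nonnegative, nondecreasing and $\ls S_j^{301}$. By Lemmata \ref{profile} and \ref{tuned}, $\nm{\psi_j}_4^4$ is constant up to $O(h_jS_j^6)$. By Proposition \ref{packet}(2), $\nm{\tilde\psi_j}_4^4-2\nm{\dy\tilde\psi_j}_2^2$ equals the same constant up to the same error. So Proposition \ref{packet}(4) gives
\begin{equation}\label{cubic}
\int_0^t\!\int\big(\tilde u_{[j]}^3-u_{[j]}^3\big)=2c_*\ep_jN_j^{2\alpha-2}\big(\mathcal K_j(t)+O(S_j^{-90})\big).
\end{equation}
We will show by downward induction that
\begin{equation}\label{fire}
\mathcal K_j(S_j^{-1/2})\geq S_j^{-51},\qquad1\le j\le J .
\end{equation}
In Steps 2 to 4 we fix $j$ and assume \eqref{fire} for $j+1$ if $j<J$. We write $d=x_{j+1}=x_j^4$ and $\vr=N_{j+1}=d^{1/Q}$.

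\medskip
\textbf{Step 2: The field of the next packet.}
Let $\chi^*=\chi(10x/d)$. We split $u=U+V$, where
\[
(\dt+L)U=\dx(\chi^*u^2),\qquad U(0)=\phi_0+\dots+\phi_j .
\]
We split $\tilde u=\tilde U+\tilde V$ in the same way, adding $\beta_0\phi_J$ to $\tilde U(0)$ if $j=J$. For $l\le5$, Proposition \ref{chain}(2) and \eqref{tail} give
\begin{equation}\label{UV}
|\dx^lU|\ls\vr^C\sum_{i\le j}\langle x-x_i\rangle^{-3-\alpha}\ \text{ on }\R,\qquad
|\dx^lV|\ls\vr^Cd^{-3-\alpha}\ \text{ for }|x|\le d/2 .
\end{equation}
The same bounds hold for $\tilde U$ and $\tilde V$.

On $|x|\le d/2$, we may replace the source $(1-\chi^*)u^2$ of $V$ by $u_{[j+1]}^2$ and drop the initial datum. Here $u_{[J+1]}=0$. This changes $\dx^lV$ by $O(\vr^Cd^{-6-2\alpha})$, since the rest of the source lies where $\mathsf r\gtrsim d+|x|$ or where $|x|\geq d^2/2$. Define
\[
\mathcal M_n(t)=\int(x-d)^n\big(\tilde u_{[j+1]}^2-u_{[j+1]}^2\big)dx,\qquad n=0,1 .
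\]
The second moments of the sources about $d$ are $\ls\vr^C$. Taylor expansion of the kernel therefore gives
\begin{multline}\label{multi}
\dx^l(\tilde V-V)=\int_0^t\big[\dx^lK_{t-t'}(x-d)\mathcal M_0(t')-\dx^{l+1}K_{t-t'}(x-d)\mathcal M_1(t')\big]dt'\\
+O\big(\vr^C(d^{-5-\alpha-l}+d^{-6-2\alpha})\big).
\end{multline}

By Proposition \ref{chain}(3), the mass and the Hamiltonian of $u_{[j+1]}$ vary by $O(\vr^Cd^{-1-\alpha})$. The identity \eqref{virial}, centered at $d$, follows from $[L,x]=(1+\alpha)D_x^\alpha$ and holds for $u_{[j+1]}$ with the same error. All of this also applies to $\tilde u_{[j+1]}$, whose datum differs negligibly. Hence $\mathcal M_0=O(\vr^Cd^{-1-\alpha})$ and
\[
\mathcal M_1(t)=-\frac23(1-\alpha)\int_0^t\!\int\big(\tilde u_{[j+1]}^3-u_{[j+1]}^3\big)+O(\vr^Cd^{-1-\alpha}).
\]

Let $\mathsf a(t)+\mathsf b(t)x$ be the first-order Taylor polynomial of $\tilde V-V$ at $x=0$. From \eqref{tail} and \eqref{multi} we obtain $|\mathsf a|\ls\vr^Cd^{-4}$, $|\mathsf b|\ls\vr^Cd^{-5-\alpha}$ and
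\begin{equation}\label{affine}
|\dx^l(\tilde V-V-\mathsf a-\mathsf bx)|\ls\vr^Cd^{-6-\alpha}\langle x\rangle^2,\qquad|x|\le d/2,\quad l\le5 .
\end{equation}
If $j=J$, then $|\mathsf b|\le d^{-6}$. If $j<J$, then \eqref{cubic} gives
\begin{equation}\label{strain}
\mathsf b(t)=\mathsf c\Big(\int_0^t(t-t')\mathcal K_{j+1}(t')dt'+O(S_{j+1}^{-90})\Big),
\end{equation}
where the real constant $\mathsf c$ satisfies $|\mathsf c|\sim\ep_{j+1}N_{j+1}^{2\alpha-2}d^{-5-\alpha}$.

\medskip
\textbf{Step 3: Removing the symmetries.}
The field $\mathsf a+\mathsf bx$ mostly translates and rescales $U$. Let $F(U)=-LU+\dx(U^2)$ and define
\[
v=\tilde U-U-\mathcal S,\qquad\mathcal S=\theta_1\dx U+\theta_2(x\dx+\alpha)U+\theta_3F(U),
\]
where $\theta_1'=2\mathsf a$, $\theta_2'=2\mathsf b$, $\theta_3'=(1+\alpha)\theta_2$ and $\theta_n(0)=0$. Then $\nm{\mathcal S}_{H^3}\ls\vr^Cd^{-4}$. Duhamel's formula for $U$ and $xU$, together with Proposition \ref{chain}(1), gives $\nm v_{H^l}\ls_l\vr^{C_0l+C}$ for all $l$. Splitting at the frequency $\vr^{2C_0}$, we get
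\begin{equation}\label{h1}
\nm v_{H^1}\ls\vr^C\nm v_2+d^{-10}.
\end{equation}

We have $U_t=F(U)+e$ with $e=\dx(\chi^*u^2-U^2)$, and $\nm e_{H^2}+d^{-1}\nm{xe}_{H^1}\ls\vr^Cd^{-3}$ by \eqref{UV}. Let $\mathbb Lg=g_t+Lg-2\dx(Ug)$. Up to terms linear in $e$, the symmetries of \eqref{eq} give
\[
\mathbb L\dx U=0,\qquad\mathbb LF(U)=0,\qquad\mathbb L(x\dx+\alpha)U=-(1+\alpha)F(U).
\]
Therefore
\[
\mathbb L\mathcal S=2\mathsf a\dx U+2\mathsf b(x\dx+\alpha)U+O_{L^2}(\vr^Cd^{-7}).
\]
On the other hand, $\nm{\langle x\rangle^2U}_{H^1}\ls\vr^Cd^{1/2}$. So \eqref{UV} and \eqref{affine} yield
\[
\chi^*(\tilde u^2-u^2)=\tilde U^2-U^2+2(\mathsf a+\mathsf bx)U+O_{H^1}\big(\vr^C(d^{-11/2-\alpha}+d^{-3}\nm v_{H^1})\big).
\]
Subtracting and using \eqref{h1}, we arrive at
\begin{equation}\label{cluster}
\begin{gathered}
(\dt+L)v=\dx(2Uv+v^2)+2(1-\alpha)\mathsf bU+E,\\
\nm E_2\ls\vr^C\big(d^{-11/2-\alpha}+d^{-3}\nm v_2\big).
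\end{gathered}
\end{equation}
Here $v(0)=0$ if $j<J$, and $v(0)=\beta_0\phi_J$ if $j=J$.

\medskip
\textbf{Step 4: Triggering the $j$th packet.}
We first show that the earlier packets do not disturb the signal. Let $t\le S_j^{-1/2}$ and $\mathfrak n(t)=\sup_{[0,t]}\nm v_2$. Fix an integer $m$ with $4^{-m}\le\delta/6$. Let $\mathcal I$ be the set of $i\geq1$ with $j-m\le i\le j$, and let $R=\min_{i\in\mathcal I}x_i$. Since $R\geq d^{4^{-m-1}}$ and $Q$ is chosen after $\delta$, the number $R$ dominates all powers $\vr^C$ below.

Let $v_i=\chi_iv$ for $i\in\mathcal I$. By Propositions \ref{packet}(3) and \ref{chain}(3), the $H^l$-norms of $u$ and $\tilde u$ on $|x-x_i|\le x_i/2$ are $\ls_lN_i(N_i\Lambda_i^{1/2})^l$. In
\[
v_i=\chi_i\big(\tilde u-u-(\tilde V-V)-\mathcal S\big)
\]
we replace $\tilde V-V$ by $\mathsf a+\mathsf bx$, and in $\mathcal S$ we replace $U$ by $u$ near the support of $\chi_i$. By \eqref{UV}, \eqref{affine} and $x_i\le d^{1/4}$, this costs $O(d^{-21/4-\alpha})$ in $H^1$. By pseudolocality, the new function is $\ls_l(N_i\Lambda_i^{1/2})^{l+C}$ in $H^l$ for every $l$. Hence the part of $v_i$ with frequencies above $N_i\Lambda_i$ is $O(d^{-21/4-\alpha})$ in $H^1$.

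Now multiply \eqref{cluster} by $\chi_i$. We have $\nm{[L,\chi_i]v}_2\ls x_i^{-1}\nm v_{H^1}$. On the support of $\chi_i$, the functions $U-u_{[i]}$ and $v-v_i$ are $O(x_i^{-2})$ in $C^1$. It follows that $\Pi\mathcal D_iv_i$ satisfies \eqref{veq} with $w=\mathcal D_iu_{[i]}$ and
\begin{equation}\label{gi}
\beta(S_it)=\frac{2(1-\alpha)}{S_i}\mathsf b(t),\qquad\nm g_2\ls\vr^C\big(d^{-21/4-\alpha}+x_i^{-1}\mathfrak n(t)\big).
\end{equation}
It differs from $\mathcal D_i(\tilde u_{[i]}-u_{[i]})$ by less than $\ep_i^{10}$ in $L^2$.

If $i<j$, then $\tau=S_it\le1$. So $|\psi_i|,|\tilde\psi_i|\le2$ by Lemma \ref{quiet}. We apply Lemma \ref{diff} up to the time $t$, with $\beta_*=\vr^C(d^{-5-\alpha}+R^{-1}\mathfrak n(t))$. Gronwall's inequality for \eqref{zeq} gives
\begin{equation}\label{lower}
\nm{v_i(t)}_2\ls\vr^C\big(d^{-5-\alpha}+R^{-1}\mathfrak n(t)\big).
\end{equation}
On the support of $1-\sum_{\mathcal I}\chi_i$ we have $|\dx(2U+v)|\ls N_j^{4^{-m}}\le S_j^{1/2}$. Indeed, only the packets $i<j-m$ and the background are not small there. The plain $L^2$-estimate for \eqref{cluster} therefore gives \eqref{lower} for $v-\sum_{\mathcal I}v_i$ as well. Summing up, we obtain
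\[
\mathfrak n(t)\ls\sup_{[0,t]}\nm{v_j}_2+\vr^Cd^{-5-\alpha}.
\]
We insert this into \eqref{gi} for $i=j$ and recall that $x_j=d^{1/4}$. This verifies the hypothesis on $g$ in Lemma \ref{diff} up to $\tau_*=S_j^{1/2}$, for any $\beta_*\geq\vr^{-C}d^{-5-\alpha}$.

It remains to check \eqref{signal}. If $j=J$, we take $\beta_*=\beta_0=d^{-5-\alpha}$. Then $z(0)=\beta_0(\psi_J(0)+O(\Delta^2))$ and $|\beta|\le d^{-6}$, so \eqref{signal} holds.

If $j<J$, then $z(0)=0$, and we use Proposition \ref{trigger} with $\beta_0=0$. Let $\mathsf c'=2(1-\alpha)\mathsf c/S_j$ and $\beta_*=|\mathsf c'|S_{j+1}^{302}$. By \eqref{strain}, we have $|\beta|\le\beta_*$ and $\beta/\mathsf c'\geq-O(S_{j+1}^{-90})$. The induction hypothesis gives $\mathcal K_{j+1}(t)\geq S_{j+1}^{-51}$ for $t\geq S_j^{-2}$. Hence $\beta/\mathsf c'\gtrsim S_j^{-2}S_{j+1}^{-51}$ for $\tau\in[1,2]$. Since $\mathsf m$ is positive and integrable,
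\[
\Big|\int_0^{\tau_*}\beta\mathsf m\,d\tau\Big|\gtrsim S_j^{-2}S_{j+1}^{-353}\beta_*=S_j^{-1414}\beta_* .
\]
In both cases $d^{-7}\le\beta_*\le d^{-5}$. So Proposition \ref{trigger} applies and proves \eqref{fire}.

\medskip
\textbf{Step 5: Passing to the limit.}
We now write $u^J$ and $\tilde u^J$ for the solutions of Step 1. By Proposition \ref{packet}, their packets satisfy
\[
\nm{u^J_{[j]}}_{H^s}+\nm{\tilde u^J_{[j]}}_{H^s}\ls N_j^{s+\alpha-1/2}\ep_j^{1/2}S_j^C\le N_j^{s-\frac34(1-\alpha)+C\delta}.
\]
The exponent is negative for small $\delta$. Together with \eqref{gaps}, this shows that the $H^s$-tails at spatial infinity are small uniformly in $t$ and $J$. By Proposition \ref{chain}(1) and the equation, all spatial derivatives are locally bounded and locally Lipschitz in time, uniformly in $J$.

Along a subsequence, $u^J\to u$ and $\tilde u^J\to\tilde u$ in $C([0,1];H^s)$, and also locally uniformly with all spatial derivatives. By pseudolocality, the limits are classical solutions. They have the same initial datum, because $\beta_0\phi_J\to0$. This datum is arbitrarily close to $\phi_0$ in $H^s$ if $N_1$ is large. Finally, \eqref{cubic} and \eqref{fire} pass to the limit and give
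\[
\int_0^{S_j^{-1/2}}\!\!\int\chi_j^3\,(\tilde u^3-u^3)\,dx\,dt\geq c_*\ep_jN_j^{2\alpha-2}S_j^{-51}>0
\]
for every $j\geq1$. Since $S_j\to\infty$, Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim is the case $s=0$. If $\alpha<3/5$, we apply Theorem \ref{main} with $s=\max\{\alpha/2,1/6\}<\frac34(1-\alpha)$. Since $H^{1/6}\subset L^3$, the mass and the Hamiltonian are continuous on $H^s$. Their conservation therefore passes to the limit.
\end{proof}

\end{document}
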